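\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Po}{\mathrm{Po}}
\newcommand{\gs}{\mathfrak{S}}
\newcommand{\sums}{\sideset{}{^*}\sum}

\begin{document}

\title{The Poisson Law for Primes in Almost All Arithmetic Progressions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove unconditionally that the primes in almost all arithmetic progressions are spaced like a Poisson process of random intensity, however slowly the modulus tends to infinity. In particular, each ordering of $k$ successive gaps in such a progression has frequency $1/k!+o(1)$. We obtain the exact Poisson law for moduli beyond $(\log N)^{2+\epsilon}$ on the Generalized Riemann Hypothesis, and beyond $N^{1/6+\epsilon}$ without it. We also show that, for all but finitely many prime moduli, every pattern of $k$ reduced residues is attained infinitely often by consecutive primes.
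\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the conjecture that the primes, viewed at the scale of their mean spacing, form a Poisson process. Let $L=\log N$, and let $\Prob$ and $\E$ refer to a real number $y$ chosen uniformly from $[N,2N]$. In terms of moments, the conjecture says that for fixed $\lambda>0$ and $k\ge1$,
\begin{equation}\label{1.1}
\E\big(\pi(y+\lambda L)-\pi(y)\big)^k\longrightarrow \sum_{j=1}^k S(k,j)\lambda^j ,
\end{equation}
where $S(k,j)$ is a Stirling number of the second kind. Gallagher \cite{Ga} deduced \eqref{1.1} from the Hardy--Littlewood prime tuple conjecture. Under hypotheses of the same type, Leung \cite{Le1,Le2} treated the whole point process, and also primes in progressions to a large modulus. Only the case $k=1$ of \eqref{1.1} has been proved. The case $k=2$ follows from the Riemann Hypothesis together with the pair correlation conjecture \cite{GM}.

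Goldston and Y{\i}ld{\i}r{\i}m \cite{GY1} computed the first three moments with a short divisor sum in place of the primes, and derived from them inequalities for small and large gaps. That approach led to the theorems on small gaps in \cite{GPY,Zh,Ma}. Recently it was shown in \cite{OA} that a positive proportion of gaps exceed any fixed multiple of the average. Lau \cite{La2} has proved, on the Elliott--Halberstam conjecture, that a positive proportion of normalized gaps lie in any given interval; for unconditional results on limit points see \cite{Me}. These theorems show that certain configurations of primes occur, but they do not give their asymptotic frequency.

We will determine such frequencies for the primes in a residue class, with no assumption about prime tuples. The modulus has to tend to infinity, but may do so as slowly as we wish, and a small set of classes has to be left out.

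By a \emph{progression} $(q,a)$ we mean a reduced residue class $a$ modulo $q$. For an interval $I\subset(0,\infty)$ let
\begin{equation}\label{1.2}
\pi_{q,a}(y,I)=\#\Big\{p\equiv a\ (q):\ \frac{p-y}{\phi(q)L}\in I\Big\}.
\end{equation}
Fix $\lambda>0$ and an integer $s\ge1$, and put $I_i=((i-1)\lambda/s,\,i\lambda/s]$ for $1\le i\le s$. Let $\mathcal L_{q,a}$ be the probability distribution of the vector
\[
\big(\pi_{q,a}(y,I_1),\dots,\pi_{q,a}(y,I_s)\big).
\]
Write $\Po(\mathbf u)$ for the distribution of $s$ independent Poisson variables with means $u_1,\dots,u_s$, and $\|\cdot\|$ for total variation distance. The Poisson conjecture for the progression is that
\begin{equation}\label{1.3}
D(N;q,a)=\big\|\mathcal L_{q,a}-\Po(\lambda/s,\dots,\lambda/s)\big\|
\end{equation}
tends to zero for every $\lambda$ and $s$.

We also allow the Poisson process to have an intensity $u$ which is first drawn from a probability measure $\sigma$ on $[0,\infty)$. Let $\mathcal M(B)$ be the set of such measures with $\int u\,d\sigma=1$ and $\int u^3\,d\sigma\le B$, and define
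\begin{equation}\label{1.4}
D_B(N;q,a)=\inf_{\sigma\in\mathcal M(B)}\Big\|\mathcal L_{q,a}-\int\Po(u\lambda/s,\dots,u\lambda/s)\,d\sigma(u)\Big\|.
\end{equation}
Our main result is the following.

\begin{theorem}\label{Theorem1}
For each $0<\delta<1$ there is a constant $B=B(\delta)$ with the following property. If $\lambda$ and $s$ are fixed, and $Q=Q(N)\le N^{1-\delta}$ tends to infinity with $N$, then
\begin{equation}\label{1.5}
\sum_{q\le Q}\frac1{q\phi(q)}\sums_{a\,(q)}D_B(N;q,a)=o(\log Q).
\end{equation}
\end{theorem}

The trivial bound for this sum is $\log Q+O(1)$. Since the growth of $Q$ is arbitrary, the theorem includes a statement about fixed moduli: given $\epsilon>0$, the sum is at most $\epsilon\log Q$ for every fixed $Q\ge Q_0$ and all large $N$.

The measure $\sigma$ describes the density of the primes in intervals somewhat longer than $\phi(q)L$. It cannot be removed in general without progress on a classical problem. Indeed, the proportion of intervals $(y,y+\lambda\phi(q)L]$ containing no prime is at most $e^{-\lambda}+D(N;q,a)$. It is not known that almost all intervals of length $N^{o(1)}$ contain primes, and on the Riemann Hypothesis this is known only for lengths beyond $\log^2N$ \cite{Se}. Where the local density of the primes can be controlled, we obtain the Poisson law itself.

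\begin{theorem}\label{Theorem2}
Fix $0<\delta<1$, $\lambda$ and $s$. Suppose either that $N^{1/6+\delta}\le Q\le N^{1-\delta}$, or that the Generalized Riemann Hypothesis holds and $(\log N)^{2+\delta}\le Q\le N^{1-\delta}$. Then
\begin{equation}\label{1.6}
\sum_{q\le Q}\frac1{\phi(q)}\sums_{a\,(q)}D(N;q,a)=o(Q).
\end{equation}
\end{theorem}

The moments of $\pi_{q,a}$ count prime tuples $n+j_1q,\dots,n+j_kq$ with $j_i$ as large as $\log N$. When $Q$ is a large power of $N$, averages of this kind are close to those in the theory of linear equations in primes \cite{GT,MRSTT}, so the top of the range in Theorem \ref{Theorem2} is not unexpected. We make no use of that theory, and our interest is in small moduli. For fixed prime moduli we find that the second moment alone gives the full law.

\begin{theorem}\label{Theorem3}
Assume that \eqref{1.1} holds for $k=2$ and every $\lambda$. Given $\lambda$, $s$ and $\epsilon>0$, there is a constant $C$ such that for each integer $P\ge2$ and all sufficiently large $N$ we have
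\[
\frac1{\ell-1}\sums_{a\,(\ell)}D(N;\ell,a)\le\epsilon
\]
for all but at most $C\log P$ of the primes $\ell$ in $(P,2P]$.
\end{theorem}

We turn to gaps. Let $p_1<p_2<\cdots$ be the primes in the progression $(q,a)$, and let $g_n=(p_{n+1}-p_n)/(\phi(q)L)$. For $\Omega\subset[0,\infty)^k$ put
\begin{equation}\label{1.7}
G_{q,a}(\Omega)=\frac{\phi(q)L}{N}\,\#\{n:\ N<p_n\le2N,\ (g_n,\dots,g_{n+k-1})\in\Omega\}.
\end{equation}

\begin{corollary}\label{Corollary1}
Let $Q$ and $B$ be as in Theorem \ref{Theorem1}. Apart from a set of progressions with $\sum1/(q\phi(q))=o(\log Q)$, every progression with $q\le Q$ can be assigned a measure $\sigma\in\mathcal M(B)$ so that the following hold uniformly. For each fixed $k$ and each fixed Borel set $\Omega$ whose boundary has measure zero,
\begin{equation}\label{1.8}
G_{q,a}(\Omega)=\int_\Omega\int u^{k+1}e^{-u(t_1+\cdots+t_k)}\,d\sigma(u)\,d\mathbf t+o(1).
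\end{equation}
For each fixed $k$ and $\lambda$,
\begin{equation}\label{1.9}
\E\,\pi_{q,a}(y,(0,\lambda])^k\ge\sum_{j=1}^kS(k,j)\lambda^j+o(1).
\end{equation}
In the ranges of Theorem \ref{Theorem2} we may instead omit a set with $\sum1/\phi(q)=o(Q)$. Then $\sigma$ may be taken to be the point mass at $1$, and \eqref{1.9} holds with equality.
\end{corollary}

The measure $\sigma$ drops out of every statistic that does not depend on the unit of length. If $\Omega$ is a cone, the substitution $\mathbf t\mapsto\mathbf t/u$ turns \eqref{1.8} into
\begin{equation}\label{1.10}
G_{q,a}(\Omega)=\int_\Omega e^{-(t_1+\cdots+t_k)}\,d\mathbf t+o(1).
\end{equation}
This is exactly the Poisson prediction, and it is unconditional for every $Q\to\infty$ with $Q\le N^{1-\delta}$. Thus in almost all progressions each of the $k!$ orderings of $k$ successive gaps has frequency $1/k!+o(1)$, and $g_{n+1}\le xg_n$ has frequency $x/(1+x)+o(1)$. Questions on the orderings of prime gaps go back to Erd\H os and Tur\'an \cite{ET}. For the full sequence of primes the monotone orderings are known to occur \cite{BFT}, but no such frequency has been determined.

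For a single gap, the density $f(t)=\int u^2e^{-ut}\,d\sigma(u)$ in \eqref{1.8} satisfies
\begin{equation}\label{1.11}
e^{-Bt}\le f(t)\le B .
\end{equation}
This follows from $1\le\int u^2d\sigma\le B$ and Jensen's inequality for the normalization of the measure $u^2d\sigma$. Hence in almost all progressions the proportion of gaps below $\eta$ has the conjectured order $\eta$, every interval receives a positive proportion of the gaps, and the tail of their distribution is bounded below by an exponential.

Our last theorem is about consecutive members of the full sequence of primes. A \emph{pattern} of length $k$ modulo $q$ is a $k$-tuple of reduced classes. It is conjectured that all $\phi(q)^k$ patterns are attained by consecutive primes, with equal limiting frequency; see \cite{LS}. Shiu \cite{Sh} proved that the constant patterns occur infinitely often. Lau \cite{La1} has given lower bounds for the number of patterns that do so. For $k=2$ and squarefree $q$ with $\phi(q)\ge64$, his bound is $\phi(q)(\phi(q)-1)/2016$.

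Let $\Delta_k(N;q)$ be the total variation distance between the uniform distribution on patterns and the distribution modulo $q$ of $k$ consecutive primes, the first of which is chosen uniformly among the primes in $(N,2N]$.

\begin{theorem}\label{Theorem4}
Let $k\ge2$, and let $q_1,\dots,q_t$ be pairwise relatively prime moduli.
\begin{enumerate}
\item[(a)] If $t$ is sufficiently large in terms of $k$, then for at least one of these moduli every pattern of length $k$ is attained by infinitely many strings of consecutive primes. In particular, this is true for all but finitely many prime moduli.
\item[(b)] There is an absolute constant $C$ such that, if $0<\epsilon<1$ and $t\ge C\epsilon^{-2}k\log(k/\epsilon)$, then $\sum_{i\le t}\Delta_k(N;q_i)\le\epsilon t$ for all sufficiently large $N$.
\end{enumerate}
\end{theorem}

We do not prove \eqref{1.1}. Nor can we name a modulus for which the conclusion of Theorem \ref{Theorem4}(a) holds non-trivially, since our arguments bound the number of exceptions without locating them.

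The idea of the proof of Theorem \ref{Theorem1} is to use the sieve upper bound for prime $k$-tuples with $k$ very large, in fact comparable to the prime moduli being tested. Consider a string of about $P$ consecutive primes. The sieve shows that any prescribed list of residues for this string is at most $\exp(O(P\log P))$ times as likely as it would be for random residues, whatever the modulus. For random residues, the chance that $t$ given primes $\ell\in(P,2P]$ all sort the string into classes in an atypical way is at most $\exp(-ctP)$. So only $O(\log P)$ primes $\ell$ can behave atypically. For the other $\ell$, passing to a residue class has the same effect as retaining each prime independently with probability $1/(\ell-1)$.

That independent thinning produces Poisson processes of random intensity is classical; see \cite{Ka}. The principle that a set of large entropy looks random modulo most primes underlies the large sieve. Its combination with a large deviation inequality is modelled on Tao's entropy decrement argument \cite{Ta}. Gallagher \cite{Ga} already used the $k$-tuple upper bound with large $k$ to estimate the tail of the distribution of primes. Poisson laws arising from the Chinese remainder theorem, for periodic sets, are proved in \cite{Ho,GK}. Theorem \ref{Theorem4}(a) is a short deduction from the Maynard--Tao theorem in the form given in \cite{BFT}, in the spirit of Pintz's arguments on Polignac numbers \cite{Pi}. It is independent of the rest of the paper.

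\medskip
\textit{Notation.} The letters $p$ and $\ell$ are reserved for primes. A star restricts a sum to reduced classes or to primitive characters. We write $[A]$ for $1$ or $0$ according as the statement $A$ is true or false. For probability measures, $\|\mu-\nu\|=\max_F(\mu(F)-\nu(F))$. Intervals $I$ are open on the left and closed on the right. The number $\delta$ is fixed, and implied constants may depend on it. The terms ``large $N$'' and $o(1)$ may depend on all parameters described as fixed, but are uniform in the progression. For a progression $(r,b)$ with $r\le N^{1-\delta}$ we set
\begin{equation}\label{1.12}
h=\phi(r)L,\qquad X_T=X_T(y)=\frac1T\,\pi_{r,b}(y,(0,T]).
\end{equation}

\section{Lemmas}

For $\mathbf j=(j_1,\dots,j_k)$, let $\nu_\ell(\mathbf j)$ be the number of classes modulo $\ell$ met by the $j_i$, and put
\[
\gs_A(\mathbf j)=\prod_{\ell\nmid A}\Big(1-\frac{\nu_\ell(\mathbf j)}\ell\Big)\Big(1-\frac1\ell\Big)^{-k}.
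\]
We need only a crude bound for the average of this product, but the constant must not depend on the modulus $W$ below.

\begin{lemma}\label{Lemma1}
Let $W\mid A$, and let $J$ be large in terms of $k$ and $W$. Sum over the integer vectors with $0=j_1<j_2<\dots<j_k\le J$ for which each $j_i$ lies in a prescribed class modulo $W$. Then, for an absolute constant $C_0$,
\begin{equation}\label{2.1}
\sum_{\mathbf j}\gs_A(\mathbf j)\le(C_0\log2k)^k\,(J/W)^{k-1}.
\end{equation}
\end{lemma}

The next lemma contains all the information about prime tuples that is used for Theorems \ref{Theorem1}--\ref{Theorem3}.

\begin{lemma}\label{Lemma2}
There is a constant $C_1=C_1(\delta)\ge1$ for which the following holds. Fix $k\ge1$, $M\ge1$ and $W\ge1$, and let $N$ be large. Let $(r,b)$ be a progression with $r\le N^{1-\delta}$ and $\gcd(r,W)=1$, and let $c_1,\dots,c_k$ be reduced classes modulo $W$. The number of tuples of primes $p_1<\dots<p_k\le p_1+Mh$ with $N<p_1\le3N$ and
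\begin{equation}\label{2.2}
p_i\equiv b\ (r),\qquad p_i\equiv c_i\ (W)\qquad(1\le i\le k)
\end{equation}
is at most
\begin{equation}\label{2.3}
\frac N{Mh}\Big(\frac{C_1k^2M}{\phi(W)}\Big)^k .
\end{equation}
Consequently the expected number of increasing $k$-tuples of primes in $(y,y+Mh]$ that satisfy \eqref{2.2} is at most $(C_1k^2M/\phi(W))^k$.
\end{lemma}

Taking $W=1$ bounds the binomial moments of $TX_T$. Thus for fixed $k$, fixed $T\ge1$ and large $N$,
\begin{equation}\label{2.4}
\E X_T^k\le B_k,
\end{equation}
where $B_k$ depends only on $k$ and $\delta$. We put $B_0=\max(1,B_1,B_2,B_3)$.

We quote three standard facts from probability. The first is due to Le Cam \cite{LC}. The second follows by adding independent Poisson variables. The third is McDiarmid's inequality \cite{Mc}.

\begin{lemma}\label{Lemma3}
\emph{(i)} The binomial distribution with parameters $n,\theta$ is within $n\theta^2$, in total variation, of the Poisson distribution with mean $n\theta$.

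\emph{(ii)} We have $\|\Po(\mathbf u)-\Po(\mathbf v)\|\le\sum_i|u_i-v_i|$.

\emph{(iii)} Let $Z$ be a function of $n$ independent random variables which changes by at most $c$ when any one of them is changed. Then $Z$ exceeds its mean by more than $\eta$ with probability at most $\exp(-2\eta^2/(nc^2))$.
\end{lemma}

The remaining lemmas concern the local density $X_T$. The first says that at most scales this density is nearly constant across an interval, although we may not know its value.

\begin{lemma}\label{Lemma4}
Fix a power of two $H\ge2$ and integers $j_0<j_1$ with $2^{j_0}\ge H$. Let $N$ be large and $r\le N^{1-\delta}$. For each progression $(r,b)$, all but at most $3B_0H^5$ of the integers $j_0\le j<j_1$ have the following property. With $T=2^jH$, every interval $I\subset(0,T]$ satisfies
\begin{equation}\label{2.5}
\E\big|\pi_{r,b}(y,I)-|I|X_T\big|\le6B_0\,2^j/H .
\end{equation}
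\end{lemma}

Let $\theta(y,Y;r,b)$ be the sum of $\log p$ over the primes $p\equiv b\ (r)$ in $(y,y+Y]$. Call $(r,b)$ \emph{regular} if $|\phi(r)\theta(N,N;r,b)-N|\le N/L$.

\begin{lemma}\label{Lemma5}
If $(r,b)$ is regular, $r\le N^{1-\delta}$ and $T\ge1$ is fixed, then $\E X_T=1+o(1)$. The sum of $1/(r\phi(r))$ over the irregular progressions with $r\le N^{1-\delta}$ is $o(1)$.
\end{lemma}

\begin{lemma}\label{Lemma6}
Let $Q$ be as in Theorem \ref{Theorem2}, and let $R=Q/\ell$ with $\ell$ fixed. For fixed $T\ge1$ and large $N$,
\begin{equation}\label{2.6}
\sum_{r\le R}\frac1{\phi(r)}\sums_{b\,(r)}\E|X_T-1|\ll R\,T^{-1/4}.
\end{equation}
The implied constant does not depend on $\ell$ or $T$.
\end{lemma}

\section{Proof of the Lemmas}

We begin with two remarks on boundary effects. Let $T\ge1$ be fixed. Counting all the integers in the progression gives $X_T\le L+1$, and we have $h/N\le LN^{-\delta}$. So replacing $y$ by $y+O(h)$ changes the expectation of any function of size $L^{O(1)}$ by $o(1)$. Also, each prime in $(N+Th,2N]$ belongs to $(y,y+Th]$ with probability $Th/N$, and only $O(TL)$ members of the progression lie within $Th$ of $N$ or $2N$. Hence for a bounded function $w$,
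\begin{equation}\label{3.1}
\E\sum_{\substack{y<p\le y+Th\\ p\equiv b\,(r)}}w(p)=\frac{Th}N\sum_{\substack{N<p\le2N\\ p\equiv b\,(r)}}w(p)+o(1).
\end{equation}

\medskip
\emph{Proof of Lemma \ref{Lemma1}.} The case $k=1$ is trivial. Let $k\ge2$, $\kappa=\binom k2$ and $z=2k^2$. By Mertens' theorem, the primes $\ell\le z$ contribute at most $(C\log2k)^k$ to $\gs_A(\mathbf j)$, with $C$ absolute. Since $1-\nu/\ell\le(1-1/\ell)^\nu$, the factor at any other prime is at most $(1-1/\ell)^{-(k-\nu_\ell)}$. Here $k-\nu_\ell$ is at most the number of pairs $i<i'$ with $\ell\mid j_{i'}-j_i$. Put
\[
g(m)=\prod_{\substack{\ell\mid m\\ \ell>z,\ \ell\nmid W}}\Big(1-\frac1\ell\Big)^{-1}.
\]
The inequality of the arithmetic and geometric means gives
\begin{equation}\label{3.2}
\gs_A(\mathbf j)\le(C\log2k)^k\prod_{i<i'}g(j_{i'}-j_i)\le(C\log2k)^k\,\frac1\kappa\sum_{i<i'}g(j_{i'}-j_i)^\kappa .
\end{equation}

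Write $g(m)^\kappa=\sum_{d\mid m}f(d)$. The function $f$ is multiplicative, and is supported on squarefree numbers composed of primes $\ell>z$ that do not divide $W$. For such a prime,
\[
0\le f(\ell)\le(1-\kappa/\ell)^{-1}-1\le k^2/\ell .
\]
Therefore $\sum_df(d)/d\le e^{1/2}$ and $\sum_df(d)d^{-1/2}\ll_k1$. For any class $c$ modulo $W$ and large $J$ it follows that
\[
\sum_{\substack{1\le m\le J\\ m\equiv c\,(W)}}g(m)^\kappa\le\sum_{d\le J}f(d)\Big(\frac J{dW}+1\Big)\le e^{1/2}\frac JW+O_k(J^{1/2})\le\frac{2J}W .
\]
For given $i<i'$, the difference $m=j_{i'}-j_i$ lies in a fixed class modulo $W$. Once $m$ is given, $\mathbf j$ is determined by its $k-2$ coordinates other than $j_1$ and $j_{i'}$, so there are at most $(2J/W)^{k-2}$ choices for $\mathbf j$. Summing \eqref{3.2} proves the lemma.

\medskip
\emph{Proof of Lemma \ref{Lemma2}.} We use Theorem 5.7 of \cite{HR} in the following form. Let $k$ be fixed, and let $A\ge1$ and the distinct integers $b_1,\dots,b_k$ be of size $x^{O(1)}$. Suppose that the number $\rho(\ell)$ of roots of $\prod_i(Am+b_i)$ modulo $\ell$ is less than $\ell$ for every $\ell$. Then the number of $m\le x$ for which all the $Am+b_i$ are prime is at most
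\begin{equation}\label{3.3}
(2^kk!+o(1))\prod_\ell\Big(1-\frac{\rho(\ell)}\ell\Big)\Big(1-\frac1\ell\Big)^{-k}\frac x{\log^kx},
\end{equation}
uniformly in $A$ and the $b_i$.

Take $A=rW$ and write $p_i=p_1+rj_i$. Then $0=j_1<\dots<j_k\le J$, where $J=Mh/r$. By \eqref{2.2}, each $j_i$ lies in a prescribed class modulo $W$. Note that $J\gg L/\log L$ tends to infinity uniformly in $r$.

For each such $\mathbf j$ we have $p_i=Am+b_i$, where $1\le b_1\le A$, $b_i=b_1+rj_i$ is prime to $A$, and $1\le m\le x=3N/A$. For large $N$ we have $\log x\ge\delta L/2$. Also $\rho(\ell)=0$ if $\ell\mid A$, and $\rho(\ell)=\nu_\ell(\mathbf j)$ otherwise. If $\rho(\ell)=\ell$ for some $\ell$ there are no tuples, because all the $p_i$ exceed $N$. So \eqref{3.3} and Lemma \ref{Lemma1} bound the total number of tuples by
\[
2^{k+1}k!\Big(\frac A{\phi(A)}\Big)^k\,\frac{3N}A\Big(\frac2{\delta L}\Big)^k(C_0\log2k)^k\Big(\frac{Mh}A\Big)^{k-1}.
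\]
The powers of $A$ cancel, and $\phi(A)L=h\phi(W)$. This gives \eqref{2.3}. For the last assertion, observe that a given tuple lies in $(y,y+Mh]$ with probability at most $Mh/N$.

\medskip
\emph{Proof of Lemma \ref{Lemma4}.} Let $V(T)=\E X_T^2$. Given $j$, put $T=2^jH$ and $T'=2^j/H\ge1$. Cut $(0,T]$ into $H^2$ cells of length $T'$, and let $X^{(m)}=X_{T'}(y+mT'h)$ for $0\le m<H^2$. The average of the $X^{(m)}$ is $X_T$. By our first remark on boundary effects,
\[
v_j:=\frac1{H^2}\sum_m\E\big(X^{(m)}-X_T\big)^2=V(2^j/H)-V(2^jH)+o(1).
\]
The sum over $j_0\le j<j_1$ telescopes. Since $0\le V\le B_0$, it is at most $2B_0\log H/\log2+o(1)$, and hence at most $3B_0H$. As $v_j\ge0$, we have $v_j\le H^{-4}$ for all but at most $3B_0H^5$ values of $j$.

An interval $I\subset(0,T]$ consists of complete cells and parts of at most two others. A complete cell contributes at most $T'|X^{(m)}-X_T|$ to $|\pi_{r,b}(y,I)-|I|X_T|$, and a partial cell contributes at most $T'(X^{(m)}+X_T)$. If $v_j\le H^{-4}$, then by Cauchy's inequality and \eqref{2.4} the left side of \eqref{2.5} is at most
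\[
T'H^2v_j^{1/2}+4T'(B_0+o(1))\le6B_0T'.
\]

\medskip
\emph{Proof of Lemma \ref{Lemma5}.} The first assertion is \eqref{3.1} with $w=1$. The Barban--Davenport--Halberstam theorem \cite[Chapter 29]{Da} gives
\[
\sum_{r\le N/L^5}\ \sums_{b\,(r)}\Big(\theta(N,N;r,b)-\frac N{\phi(r)}\Big)^2\ll\frac{N^2}{L^4}.
\]
An irregular progression contributes at least $N^2/(L^2r\phi(r))$ to this sum. The sum of $1/(r\phi(r))$ over these progressions is therefore $O(L^{-2})$.

\medskip
\emph{Proof of Lemma \ref{Lemma6}.} Put $Y=T^{1/2}RL$, which does not depend on $r$, and let
\[
U_{r,b}=\E\Big|\frac{\phi(r)}Y\theta(y,Y;r,b)-1\Big|,\qquad
\theta'(y,\chi)=\sum_{y<p\le y+Y}\chi(p)\log p-[\chi\text{ is principal}]\,Y.
\]
The primes here exceed $r$, so $\theta'(y,\chi)$ is unchanged when $\chi$ is replaced by the primitive character inducing it. By orthogonality,
\begin{equation}\label{3.4}
\sum_{r\le R}\frac1{\phi(r)}\sums_{b\,(r)}U_{r,b}^2\le\frac R{Y^2}\sum_{d\le R}\frac1d\sums_{\chi\,(d)}\E|\theta'(y,\chi)|^2 .
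\end{equation}

Let $d_0=L^{1+\delta/2}$. For $d>d_0$ we apply the large sieve \cite[Chapter 27]{Da} in dyadic ranges. Since $\E\sum_{y<p\le y+Y}\log^2p\ll YL$, these terms contribute to the sum over $d$ an amount
\[
\ll(R+Y/d_0)\,YL=Y^2\big(T^{-1/2}+o(1)\big).
\]

We claim that the terms $d\le d_0$ contribute $o(Y^2)$. Suppose first that $Q\ge N^{1/6+\delta}$. Theorem 1.1 of \cite{Ko}, with the zero density exponent $12/5+\epsilon$ recorded there, states that for fixed $\epsilon>0$ and $A\ge1$,
\[
\E\sum_{d\le d_0}\ \max_{\gcd(a,d)=1}\Big|\theta(y,Y;d,a)-\frac Y{\phi(d)}\Big|\ll_{\epsilon,A}\frac Y{L^A},
\]
provided that $d_0^2N^{1/6+\epsilon}\le Y\le N$. Now $|\theta'(y,\chi)|$ is at most $\phi(d)$ times the maximum on the left, and it is trivially $O(YL)$. The terms in question thus contribute $O_A(Y^2d_0L^{1-A})$, which proves the claim in this case.

On the Generalized Riemann Hypothesis we use Prachar's estimate \cite{Pr} (see also \cite{GY2}). For $d\le Y\le N$ it states that
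\[
\sums_{a\,(d)}\E\Big(\psi(y+Y;d,a)-\psi(y;d,a)-\frac Y{\phi(d)}\Big)^2\ll YL^2 .
\]
The contribution of higher prime powers in $(y,y+Y]$ is $O(YL)$ and has mean $O(YN^{-1/2})$, so its mean square is $O(Y^2LN^{-1/2})$. By orthogonality, the terms $d\le d_0$ contribute $O(d_0YL^2+d_0Y^2LN^{-1/2})$. This is $o(Y^2)$, because $Y\ge L^{3+\delta}/\ell$.

It now follows from \eqref{3.4} and Cauchy's inequality that
\begin{equation}\label{3.5}
\sum_{r\le R}\frac1{\phi(r)}\sums_{b\,(r)}U_{r,b}\ll RT^{-1/4}.
\end{equation}

It remains to change the length from $Y$ to $Y'=Th$. We have $\phi(r)\theta(y,Y';r,b)/Y'=X_T(1+O(1/L))$. If $Y'\ge Y$, put $m=\lfloor Y'/Y\rfloor$. Comparing with intervals of lengths $mY$ and $(m+1)Y$ gives
\[
|\phi(r)\theta(y,Y';r,b)-Y'|\le Y+\sum_{i=0}^m|\phi(r)\theta(y+iY,Y;r,b)-Y|.
\]
Hence $\E|X_T-1|\le Y/Y'+2U_{r,b}+o(1)$. If $Y'<Y$ we use $\E|X_T-1|\le B_0+1$. In both cases
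\[
\E|X_T-1|\ll U_{r,b}+(Y/Y')^{1/2}+o(1)=U_{r,b}+T^{-1/4}(R/\phi(r))^{1/2}+o(1).
\]
Since $\sum_{r\le R}(R/\phi(r))^{1/2}\ll R$, the lemma follows from \eqref{3.5}.

\section{Residue classes as a random thinning}

Let $(r,b)$ be a progression and let $\ell\nmid r$. There are $\ell-1$ progressions $(\ell r,a)$ with $a\equiv b\ (r)$, one for each reduced class $e$ modulo $\ell$. We write $a=a(e)$. Since $\phi(\ell r)=(\ell-1)\phi(r)$, the number $\pi_{\ell r,a(e)}(y,I_i)$ counts the primes congruent to $e$ modulo $\ell$ among the
\[
n_{\ell,i}(y)=\pi_{r,b}\big(y,(\ell-1)I_i\big)
\]
primes of the larger progression in the same interval. If each of these primes chose its class at random, then $\mathcal L_{\ell r,a(e)}$ would be close to
\begin{equation}\label{4.1}
\mathcal C_{r,b,\ell}=\E\,\Po\Big(\frac{n_{\ell,1}(y)}{\ell-1},\dots,\frac{n_{\ell,s}(y)}{\ell-1}\Big).
\end{equation}
We measure the failure of this by
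\begin{equation}\label{4.2}
\Theta(r,b,\ell)=\frac1{\ell-1}\sums_{e\,(\ell)}\big\|\mathcal L_{\ell r,a(e)}-\mathcal C_{r,b,\ell}\big\| .
\end{equation}
Theorems \ref{Theorem1}--\ref{Theorem3} all rest on the following result.

\begin{theorem}\label{Theorem4.1}
Fix $\lambda$, $s$ and $0<\epsilon<1$. There is a constant $C_2=C_2(\delta,\lambda,s,\epsilon)$ with the following property. Let $P\ge2$ be a fixed integer and let $N$ be large. Then for every progression $(r,b)$ with $r\le N^{1-\delta}$, at most $C_2\log P$ primes $\ell\in(P,2P]$ with $\ell\nmid r$ satisfy $\Theta(r,b,\ell)>\epsilon$.
\end{theorem}

\emph{Proof.} By enlarging $C_2$ we may suppose that $P$ is large in terms of $\delta,\lambda,s,\epsilon$. Let $\mathcal S$ be the set of primes in question, and suppose that $t=|\mathcal S|\ge1$. Let $W$ be the product of these primes. For fixed $P$ there are finitely many possible $W$, so Lemma \ref{Lemma2} applies uniformly to all of them.

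Put
\[
M=2(\lambda+1)P,\qquad K=\lceil4B_0M/\epsilon\rceil .
\]
Let $k(y)$ be the number of primes congruent to $b$ modulo $r$ in $(y,y+Mh]$. By \eqref{2.4},
\begin{equation}\label{4.3}
\Prob(k(y)>K)\le\epsilon/4 .
\end{equation}
List these primes in increasing order, and let $\mathbf c(y)$ be the resulting word of $k(y)$ reduced classes modulo $W$.

For each $\ell\in\mathcal S$ and each reduced class $e$ modulo $\ell$, choose a set $F_{\ell,e}\subset\mathbb Z^s$ with
\begin{equation}\label{4.4}
\mathcal L_{\ell r,a(e)}(F_{\ell,e})-\mathcal C_{r,b,\ell}(F_{\ell,e})=\big\|\mathcal L_{\ell r,a(e)}-\mathcal C_{r,b,\ell}\big\| .
\end{equation}
We combine all these tests into one statistic, defined on arbitrary words.

Let $k\ge0$, and let $\mathbf n=(n_{\ell,i})$, for $\ell\in\mathcal S$ and $1\le i\le s$, be an array of non-negative integers with $\sum_in_{\ell,i}\le k$ for each $\ell$. Write $\mathbf n_\ell=(n_{\ell,1},\dots,n_{\ell,s})$. Starting from $1$, mark off in $\{1,\dots,k\}$ consecutive blocks $\mathcal B_{\ell,1},\dots,\mathcal B_{\ell,s}$ of these lengths. For a word $\mathbf c=(c_1,\dots,c_k)$ of reduced classes modulo $W$, let $\mathbf v_{\ell,e}$ be the vector whose $i$-th entry is
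\[
\#\{j\in\mathcal B_{\ell,i}:\ c_j\equiv e\ (\ell)\}.
\]
Define
\begin{equation}\label{4.5}
Z_{k,\mathbf n}(\mathbf c)=\frac1t\sum_{\ell\in\mathcal S}\frac1{\ell-1}\sums_{e\,(\ell)}\Big([\mathbf v_{\ell,e}\in F_{\ell,e}]-\Po\Big(\frac{\mathbf n_\ell}{\ell-1}\Big)(F_{\ell,e})\Big).
\end{equation}

We first evaluate this on the primes. Let $Z(y)$ be its value for $k=k(y)$, $n_{\ell,i}=n_{\ell,i}(y)$ and $\mathbf c=\mathbf c(y)$. These data are allowed because $(\ell-1)\lambda\le M$. With them, the $i$-th entry of $\mathbf v_{\ell,e}$ is $\pi_{\ell r,a(e)}(y,I_i)$. So by \eqref{4.1}, \eqref{4.2} and \eqref{4.4},
\[
\E Z(y)=\frac1t\sum_{\ell\in\mathcal S}\Theta(r,b,\ell)>\epsilon .
\]
As $Z(y)\le1$, we have $\Prob(Z(y)>\epsilon/2)\ge\epsilon/2$. Also $Z(y)=0$ when $k(y)=0$. With \eqref{4.3} this gives
\begin{equation}\label{4.6}
\Prob\big(Z(y)>\epsilon/2,\ 1\le k(y)\le K\big)\ge\epsilon/4 .
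\end{equation}

We next evaluate \eqref{4.5} on a random word. Fix $1\le k\le K$ and $\mathbf n$, and choose $\mathbf c$ uniformly from the $\phi(W)^k$ words. By the Chinese remainder theorem, the $kt$ residues $c_j\bmod\ell$ are independent and uniformly distributed over the reduced classes. The entries of $\mathbf v_{\ell,e}$ are then independent binomial variables with parameters $n_{\ell,i}$ and $1/(\ell-1)$. By Lemma \ref{Lemma3}(i), the mean of $Z_{k,\mathbf n}$ is at most $K/P^2$, which is at most $\epsilon/4$ since $P$ is large.

Changing one residue $c_j\bmod\ell$ affects at most two of the vectors $\mathbf v_{\ell,e}$. It therefore changes $Z_{k,\mathbf n}$ by at most $2/(tP)$. Lemma \ref{Lemma3}(iii), with $\eta=\epsilon/4$, shows that
\begin{equation}\label{4.7}
\#\{\mathbf c:\ Z_{k,\mathbf n}(\mathbf c)>\epsilon/2\}\le\phi(W)^k\exp\Big(-\frac{\epsilon^2tP^2}{32K}\Big).
\end{equation}

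Finally we compare the two. By Lemma \ref{Lemma2}, for each word $\mathbf c$ of length $1\le k\le K$,
\[
\Prob\big(k(y)=k,\ \mathbf c(y)=\mathbf c\big)\le(C_1K^2M)^K\phi(W)^{-k}.
\]
For each $k$ there are at most $(K+1)^{st}$ arrays $\mathbf n$. We sum over $k$, over $\mathbf n$, and over the words counted in \eqref{4.7}. By \eqref{4.6},
\begin{equation}\label{4.8}
\frac\epsilon4\le K(K+1)^{st}(C_1K^2M)^K\exp\Big(-\frac{\epsilon^2tP^2}{32K}\Big).
\end{equation}
Both $K$ and $M$ have the order of magnitude $P$, with constants depending on $\delta,\lambda,\epsilon$. Taking logarithms in \eqref{4.8} gives
\[
t\big(cP-s\log(K+1)\big)\le CP\log P,
\]
where $c,C>0$ depend only on these parameters. For large $P$ the bracket is at least $cP/2$. Hence $t\le(2C/c)\log P$, as required.

\section{Proof of Theorem \ref{Theorem1}}

We take $B=2B_0$. Let $\eta>0$ be small, with $1/\eta$ an integer. Let $C_2$ be the constant in Theorem \ref{Theorem4.1} for $\epsilon=\eta$. Choose a power of two $H$ with $H\ge2\lambda+2$ and $6B_0s/H\le\eta$. Then choose $j_0$ large in terms of all the preceding quantities. Put $j_1=j_0/\eta$, and let $\mathcal P$ be the set of primes in $(2^{j_0},2^{j_1}]$. This set is fixed as $N\to\infty$. By Mertens' theorem,
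\begin{equation}\label{5.1}
\sum_{\ell\in\mathcal P}\frac1\ell\ll\log\frac1\eta,\qquad
\prod_{\ell\in\mathcal P}\Big(1-\frac1\ell+\frac1{\ell^2}\Big)\le2\eta .
\end{equation}

The integers $q$ which no $\ell\in\mathcal P$ divides exactly once form a periodic set, whose density is the product in \eqref{5.1}. They contribute at most $2\eta\log Q+O_{\mathcal P}(1)$ to \eqref{1.5}. Every other $q$ has the form $\ell r$ with $\ell\in\mathcal P$ and $\ell\nmid r$. The sum in \eqref{1.5} is therefore at most
\begin{equation}\label{5.2}
2\eta\log Q+O_{\mathcal P}(1)+\sum_{r\le Q}\frac1{r\phi(r)}\sums_{b\,(r)}\ \sum_{\substack{\ell\in\mathcal P\\ \ell\nmid r}}\frac{\overline D(r,b,\ell)}\ell,
\end{equation}
where $\overline D(r,b,\ell)\le1$ is the average of $D_B(N;\ell r,a(e))$ over the reduced classes $e$. By Lemma \ref{Lemma5}, the irregular progressions $(r,b)$ contribute $o(1)$.

Let $(r,b)$ be regular. Call a prime $\ell\in\mathcal P$ with $\ell\nmid r$ and $2^j<\ell\le2^{j+1}$ \emph{good} if $\Theta(r,b,\ell)\le\eta$ and $j$ has the property in Lemma \ref{Lemma4}. The sum of $1/\ell$ over any one range $(2^j,2^{j+1}]$ is $O(1/j)$. So by Theorem \ref{Theorem4.1} and Lemma \ref{Lemma4},
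\begin{equation}\label{5.3}
\sum_{\ell\text{ not good}}\frac1\ell\ll C_2\sum_{j\ge j_0}\frac j{2^j}+\frac{B_0H^5}{j_0}\le\eta,
\end{equation}
by our choice of $j_0$.

Now let $\ell$ be good, and put $T=2^jH$. Each interval $(\ell-1)I_i$ lies in $(0,T]$, and $\ell-1\ge2^j$. Thus \eqref{2.5} gives
\[
\E\Big|\frac{n_{\ell,i}(y)}{\ell-1}-\frac\lambda sX_T\Big|\le\frac{6B_0}H\le\frac\eta s .
\]
By Lemma \ref{Lemma5} we have $\E X_T=1+o(1)$. Let $\sigma$ be the distribution of $X_T/\E X_T$. It has mean $1$, and by \eqref{2.4} its third moment is at most $2B_0$ for large $N$. So $\sigma\in\mathcal M(B)$. By Lemma \ref{Lemma3}(ii),
\[
\Big\|\mathcal C_{r,b,\ell}-\int\Po(u\lambda/s,\dots,u\lambda/s)\,d\sigma(u)\Big\|\le\eta+\lambda|\E X_T-1|\le2\eta .
\]
Together with $\Theta(r,b,\ell)\le\eta$, this shows that $\overline D(r,b,\ell)\le3\eta$.

By \eqref{5.1} and \eqref{5.3}, the inner sum in \eqref{5.2} is $O(\eta\log(1/\eta))$ for every regular progression. Hence the sum in \eqref{1.5} is
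\[
O\big(\eta\log(1/\eta)\log Q\big)+O_{\mathcal P}(1),
\]
where the first implied constant is absolute. Since $Q\to\infty$ and $\eta$ is arbitrary, Theorem \ref{Theorem1} follows.

\section{Proof of Theorems \ref{Theorem2} and \ref{Theorem3}}

Let $T_\ell=(\ell-1)\lambda/s$, and suppose that $\ell$ is fixed and $T_\ell\ge1$. The number $n_{\ell,i}(y)/(\ell-1)$ is $\lambda/s$ times the value of $X_{T_\ell}$ at a shift of $y$ by $O(h)$. By Lemma \ref{Lemma3}(ii) and the triangle inequality,
\begin{equation}\label{6.1}
\frac1{\ell-1}\sums_{e\,(\ell)}D(N;\ell r,a(e))\le\Theta(r,b,\ell)+\lambda\,\E|X_{T_\ell}-1|+o(1).
\end{equation}

\medskip
\emph{Proof of Theorem \ref{Theorem2}.} Choose $\eta$, $C_2$, $j_0$ and $\mathcal P$ as in Section 5. For large $N$, there are at most $3\eta Q$ moduli $q\le Q$ which no $\ell\in\mathcal P$ divides exactly once. By \eqref{6.1}, the sum in \eqref{1.6} is at most
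\[
3\eta Q+\sum_{\ell\in\mathcal P}\ \sum_{\substack{r\le Q/\ell\\ \ell\nmid r}}\frac1{\phi(r)}\sums_{b\,(r)}\Big(\Theta(r,b,\ell)+\lambda\,\E|X_{T_\ell}-1|\Big)+o(Q).
\]

The terms with $\Theta(r,b,\ell)\le\eta$ contribute $O(\eta\log(1/\eta)Q)$ to the sum of $\Theta$. If $2^j<\ell\le2^{j+1}$, then $r\le Q/2^j$. For each such $(r,b)$, at most $C_2j$ primes $\ell$ in this range have $\Theta(r,b,\ell)>\eta$. The remaining values of $\Theta$ thus contribute at most $C_2Q\sum_{j\ge j_0}j2^{-j}\le\eta Q$.

By Lemma \ref{Lemma6}, the terms involving $X_{T_\ell}$ contribute
\[
\ll_{\lambda,s}\ Q\sum_{\ell>2^{j_0}}\ell^{-5/4},
\]
which is at most $\eta Q$ once $j_0$ is large enough. Since $\eta$ is arbitrary, \eqref{1.6} follows.

\medskip
\emph{Proof of Theorem \ref{Theorem3}.} We may assume $\epsilon<1$. Take $r=1$ and $\delta=1/2$. The hypothesis and the prime number theorem give $\E(X_T-1)^2\to1/T$ for each fixed $T$. If $P$ is large in terms of $\lambda$, $s$ and $\epsilon$, the last two terms in \eqref{6.1} therefore total at most $\epsilon/2$ for all $\ell\in(P,2P]$ and large $N$. The result follows from Theorem \ref{Theorem4.1} with $\epsilon/2$ in place of $\epsilon$. Smaller $P$ are covered by enlarging $C$.

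\section{Application to gaps between primes}

We now prove Corollary \ref{Corollary1}. Theorem \ref{Theorem1} holds with $\lambda=2^m$ and $s=4^m$ for each fixed $m$. So we can choose $m=m(N)\to\infty$ slowly enough that the sum in \eqref{1.5}, for these parameters, is at most $m^{-2}\log Q$. Discard the progressions with $D_B(N;q,a)\ge1/m$; for them $\sum1/(q\phi(q))\le m^{-1}\log Q$. To each remaining progression assign a measure $\sigma\in\mathcal M(B)$ for which the distance in \eqref{1.4} is less than $1/m$. In the ranges of Theorem \ref{Theorem2} we argue in the same way from \eqref{1.6}, with $\sigma$ the point mass at $1$.

It suffices to prove \eqref{1.8} and \eqref{1.9} along an arbitrary sequence of remaining progressions with $N\to\infty$. We may also pass to a subsequence on which $\sigma$ converges weakly to a limit $\sigma_\infty$. The bound on third moments shows that $\sigma_\infty$ is a probability measure with mean $1$.

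Let $t_1<t_2<\cdots$ be the numbers $(p-y)/(\phi(q)L)$, for the primes $p>y$ in the progression. Let $t_1'<t_2'<\cdots$ be a Poisson process on $(0,\infty)$ whose intensity $u$ has distribution $\sigma$. By the choice of $\sigma$, we can realize the two processes on one probability space so that, outside an event of probability at most $1/m$, they have equal numbers of points in each of the $4^m$ cells of length $2^{-m}$ that make up $(0,2^m]$. Outside that event, $|t_i-t_i'|\le2^{-m}$ whenever either number is at most $2^m$.

Let $F$ be a Lipschitz function of compact support on $[0,\infty)^k$. Put
\[
\Phi=\sum_{t_i\le1}F(t_{i+1}-t_i,\dots,t_{i+k}-t_{i+k-1}),
\]
and define $\Phi'$ in the same way from the $t_i'$. When the cell counts agree and $m$ is large, the two sums have the same number of terms, and corresponding terms differ by $O_F(2^{-m})$. For both processes the number of points in $(0,1]$ has bounded second moment. By Cauchy's inequality, the exceptional event contributes $O_F(m^{-1/2})$ to either expectation. Hence $\E\Phi=\E\Phi'+o(1)$.

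By \eqref{3.1} we have $\E\Phi=\int F\,dG_{q,a}+o(1)$. A Poisson process of intensity $u$ has on average $u$ points in $(0,1]$, and the gaps following a point are independent and exponential with parameter $u$. Therefore
\begin{equation}\label{7.1}
\int F\,dG_{q,a}=\int F(\mathbf t)f_\sigma(\mathbf t)\,d\mathbf t+o(1),\qquad
f_\sigma(\mathbf t)=\int u^{k+1}e^{-u(t_1+\cdots+t_k)}\,d\sigma(u).
\end{equation}
The same argument with $F=1$ shows that $G_{q,a}$ has total mass $1+o(1)$.

The functions $f_\sigma$ and $f_{\sigma_\infty}$ are probability densities, since both measures have mean $1$. For $\mathbf t\ne0$ the integrand defining $f_\sigma$ is bounded and continuous in $u$. So $f_\sigma\to f_{\sigma_\infty}$ pointwise for $\mathbf t\ne0$, and hence in $L^1$ by Scheff\'e's lemma. It follows from \eqref{7.1} that $G_{q,a}$ converges weakly to $f_{\sigma_\infty}(\mathbf t)\,d\mathbf t$. This proves \eqref{1.8}.

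For the moments, fix $\lambda>0$. The cell containing $\lambda$ contains a point $t_i'$ with probability at most $2^{-m}$. Thus $\pi_{q,a}(y,(0,\lambda])$ converges in distribution to a Poisson variable with random mean $u\lambda$, where $u$ has distribution $\sigma_\infty$. By \eqref{2.4} its $(k+1)$-st moment is bounded. Its $k$-th moment therefore converges to
\[
\sum_{j=1}^kS(k,j)\lambda^j\int u^j\,d\sigma_\infty(u).
\]
Each integral is at least $1$ by Jensen's inequality, and equals $1$ when $\sigma_\infty$ is the point mass at $1$. This completes the proof of Corollary \ref{Corollary1}.

\section{Application to residues of consecutive primes}

\emph{Proof of Theorem \ref{Theorem4}(a).} We use Theorem 1 of \cite{BFT}. It states that for each $k\ge2$ there is an integer $K=K(k)$ with the following property. Let $b_1<\dots<b_K$ be integers which omit at least one class modulo every prime, and let $W\ge1$ be prime to $b_1\cdots b_K$. Then there is a set $S\subset\{1,\dots,K\}$ with $|S|=k$ such that, for infinitely many $n$, the numbers $Wn+b_i$ with $i\in S$ are consecutive primes.

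Suppose that $t\ge\binom Kk$, and that each of the given moduli has a pattern of length $k$ which occurs only finitely often. Assign to each $k$-element set $S\subset\{1,\dots,K\}$ a modulus $q_S$ from the list, using a different member of the list for each $S$. Let $\mathbf a_S$ be such a pattern modulo $q_S$, and put $W=\prod_Sq_S$.

By the Chinese remainder theorem and Dirichlet's theorem, we can choose primes $\max(K,W)<b_1<\dots<b_K$ such that, for every $S$,
\[
(b_i)_{i\in S}\equiv\mathbf a_S\ (q_S),\qquad b_i\equiv1\ (q_S)\quad\text{for } i\notin S .
\]
The $b_i$ omit the class $0$ modulo each prime up to $K$, and there are too few of them to cover all the classes modulo a larger prime. They are also prime to $W$. So for some $S$ the numbers $Wn+b_i$, $i\in S$, are consecutive primes infinitely often. These primes have the pattern $\mathbf a_S$ modulo $q_S$, which is a contradiction. In particular, fewer than $\binom Kk$ prime moduli can have a pattern of length $k$ that occurs only finitely often.

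\medskip
\emph{Proof of Theorem \ref{Theorem4}(b).} Let $W=q_1\cdots q_t$. In this proof, probabilities refer to a string of $k$ consecutive primes whose first member is chosen uniformly among the primes in $(N,2N]$. Let $\mathbf c$ be the pattern of this string modulo $W$. Suppose that $\sum_i\Delta_k(N;q_i)>\epsilon t$ for some large $N$.

For each $i$, choose a set $F_i$ of patterns modulo $q_i$ whose probability exceeds $|F_i|/\phi(q_i)^k$ by $\Delta_k(N;q_i)$. Put
\[
Z(\mathbf c)=\frac1t\sum_{i\le t}\Big([\mathbf c\bmod q_i\in F_i]-\frac{|F_i|}{\phi(q_i)^k}\Big).
\]
Then $Z\le1$, and the mean of $Z$ exceeds $\epsilon$. So $Z>\epsilon/2$ with probability at least $\epsilon/2$. By the prime number theorem, the mean diameter of the string is $(k-1+o(1))L$. Put $M=4k/\epsilon$. With probability at least $\epsilon/4$, we therefore have $Z>\epsilon/2$ and the diameter is at most $ML$.

For a uniformly random pattern modulo $W$, the $t$ terms of $Z$ are independent and have mean zero. By Lemma \ref{Lemma3}(iii), at most $\phi(W)^k\exp(-\epsilon^2t/2)$ patterns have $Z>\epsilon/2$. Apply Lemma \ref{Lemma2} with $r=1$ and $\delta=1/2$, so that $C_1$ is absolute. It shows that each pattern occurs with diameter at most $ML$ with probability at most $2(C_1k^2M/\phi(W))^k$. Hence
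\[
\frac\epsilon4\le2\Big(\frac{4C_1k^3}\epsilon\Big)^k\exp\Big(-\frac{\epsilon^2t}2\Big).
\]
This forces $t\ll\epsilon^{-2}k\log(k/\epsilon)$, with an absolute implied constant, and Theorem \ref{Theorem4} is proved.

\end{document}
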